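\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eh}{\varepsilon_h}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE Fluctuations in the Condensed Phase\\[5pt] of the Bose--Hubbard Gas}\\[20pt]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
In this paper we determine the size of the field and density fluctuations in the whole condensed phase of an interacting Bose gas. The gas is the Bose--Hubbard model in three or more dimensions, at arbitrary coupling, filling and temperature. We prove an infrared bound without reflection positivity, which shows that Bogoliubov's $1/k^2$ theorem gives the correct order. We also prove that condensation implies superfluidity, with $\rho_s\ge\rho_0^2/\rho$. The compressibility is bounded at all wave numbers, so density fluctuations are normal at positive temperature. In the ground state the structure factor is of order $|k|$, the momentum distribution is of order $1/|k|$, and the spectral weight lies at energies of order $|k|$. Field fluctuations are Gaussian if the gauge breaking field is not removed too fast. The new tool is a diamagnetic inequality for a gauge field that rotates two copies of the gas into each other.
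\begin{center}{\bf Keywords}\end{center}
Quantum Fluctuations, Bose--Einstein Condensation, Infrared Bounds, Superfluidity, Phonons.
\end{abstract}

\section{Introduction}

Field and density fluctuations of the ideal Bose gas can be computed in closed form. They depend on the boundary conditions and on the rate at which a gauge breaking field is removed, and in the condensed phase both are abnormally large \cite{ABV,LV}. Lauwers and Verbeure \cite{LV} ask how much of this survives when the particles interact. The answer expected in physics goes back to Bogoliubov, Feynman, and Gavoret and Nozi\`eres \cite{B47,F,GN}. Whatever the strength of the repulsion, a condensed gas should be a superfluid of finite compressibility, and its long-wavelength fluctuations should be those of sound waves. For simplified models the corresponding fluctuation operators were constructed in \cite{MV}.

For short-range interactions in the thermodynamic limit, only one side of this picture is classical. Bogoliubov's $1/k^2$ theorem \cite{B70} and its ground state analogue \cite{PS} bound field fluctuations from below. Upper bounds come from reflection positivity \cite{FSS,DLS,KLS}, which for bosons requires hard cores and half filling. The excitation spectrum, superfluidity and limiting distributions have been derived in mean-field and Gross--Pitaevskii limits \cite{S,DN,BBCS,LSY,DNN,DNR}. Recently condensation was proved for the dilute continuum gas in the thermodynamic limit, and its momentum distribution was found on the scale of the inverse healing length as the density tends to zero \cite{O1,O2}. N\'eel order was obtained for the Hubbard model, which is not reflection positive in the spin channel \cite{MS}. These works do not determine the fluctuations of a Bose gas as $k\to0$ at fixed coupling.

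We treat this problem for the Bose--Hubbard model in dimension $\nu\ge3$. Repulsion makes it too costly for a positive fraction of the particles to gather at a wall, as they do in \cite{LV}. We therefore study the bulk condensate, with periodic boundary conditions. Let $\rho$ be the density and $\rho_0$ the condensate density, defined by quasi-averages. Our main conclusion is that the single hypothesis $\rho_0>0$ implies
\begin{equation}\label{main}
\rho_s\ge\frac{\rho_0^2}{\rho},\qquad
\chi(n_k)\asymp1,\qquad
S(n_k)\asymp\beta^{-1}+|k|,\qquad
N(k)+\tfrac12\asymp\frac{\beta^{-1}+|k|}{|k|^2}.
\end{equation}
Here $\rho_s$ is the superfluid density, $\chi(n_k)$ the compressibility at wave number $k$, $S(n_k)$ the structure factor and $N(k)$ the momentum distribution. The sign $\asymp$ stands for upper and lower bounds with constants independent of $k$. In the ground state we show in addition that the spectral weight of the density and of the field lies at energies of order $|k|$. There is no small parameter. The results hold arbitrarily close to the phase boundary, with constants that deteriorate there. They are proved in finite volume, so they also apply to coupled limits as in \cite{LV}, where the field vanishes with the volume. We obtain Gaussian field fluctuations for a range of such limits.

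The method starts from two independent copies of the gas. In sum and difference variables their Hamiltonian has non-positive off-diagonal elements. This is Ginibre's duplication \cite{G}, carried out for the Bose--Hubbard model by Miyao \cite{M}. We apply Simon's diamagnetic inequality \cite{Si} to a gauge field that acts with opposite signs on the two variables. Such a field mixes the copies. If the second copy is condensed, the first one sees a shift of its Bose field, and diamagnetism becomes Gaussian domination. To reach the density we let the gauge field depend on the density itself. To our knowledge these two steps are new. Bounds on currents with diagonal multipliers appear in a different setting in \cite{MS}.

\section{The Model}

\subsection{The Hamiltonian and its Equilibrium States}

Let $\Lambda=(\mathbb Z/L\mathbb Z)^\nu$ with $L\ge3$, and $V=L^\nu$. The letters $x,y,z$ denote sites, $k,q,p$ denote wave vectors, and $(y,z)$ runs over ordered pairs of neighbours. The lattice Laplacian $-\Delta$ has eigenvalues $\varepsilon(k)=2\sum_i(1-\cos k_i)$. On the Bose Fock space we consider
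\begin{equation}\label{H}
H=\sum_x\Big(a_x^\dagger(-\Delta a)_x+\frac U2a_x^{\dagger2}a_x^2-\mu n_x-h(a_x+a_x^\dagger)\Big),
\end{equation}
with $n_x=a_x^\dagger a_x$, $U>0$ and $h>0$. Let $\omega$ be the Gibbs state at inverse temperature $\beta\in(0,\infty]$. In the occupation basis $\e^{-tH}$ has positive entries, so there is a unique ground state $\Psi$, of energy $E_0$. Estimates that are uniform in large $\beta$ extend to $\beta=\infty$ by taking the limit at fixed $L$.

Unbounded operators cause no difficulty in finite volume. With $\cN=\sum_xn_x$, the interaction grows like $\cN^2$. The only term that does not commute with $\cN$ is bounded by a multiple of $(\cN+1)^{1/2}$. Expanding in that term shows that all moments of $\cN$ are finite, and that the traces below are limits of their versions with a cut-off on the particle number.

We write
\begin{gather*}
m=\omega(a_x)>0,\qquad\rho=\omega(n_x),\qquad\tau=\omega(a_y^\dagger a_z)\le\rho\quad(y,z\text{ neighbours}),\\
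b_x=a_x-m,\qquad\tilde n_x=n_x-\rho,\qquad s=h/m,\qquad D=-\Delta+s,\qquad\eh(k)=\varepsilon(k)+s .
\end{gather*}
By convexity of the pressure, $m$ is non-decreasing in $h$. Since $-\Delta a-h=Db-sa$, the equation of motion is
\begin{equation}\label{eom}
[H,a_x^\dagger]=(Db^\dagger)_x-(\mu+s)a_x^\dagger+Ua_x^{\dagger2}a_x .
\end{equation}
Taking expectations gives
\begin{equation}\label{eom2}
(\mu+s)m=U\omega(a_x^{\dagger2}a_x)\ge0 .
\end{equation}
We shall use the following weak form of the energy--entropy inequality \cite{FV}:
\begin{equation}\label{eeb}
\beta\,\omega(O^\dagger[H,O])\ge\omega(O^\dagger O)-\omega(OO^\dagger).
\end{equation}
It follows from $t\ge1-\e^{-t}$ in an eigenbasis of $H$.

\begin{lemma}\label{apriori}
Replace the field term in \eqref{H} by $-\sum_x(h_xa_x^\dagger+\bar h_xa_x)$, with arbitrary $h_x\in\mathbb C$. At a site $y$ where $\omega(n_y)$ is maximal,
\[
U\omega(n_y^2)\le(U+\mu)\,\omega(n_y)+|h_y|\,\omega(n_y)^{1/2}+\beta^{-1}.
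\]
\end{lemma}
\begin{proof}
Take $O=a_y$ in \eqref{eeb}. We have $[H,a_y]=(\Delta a)_y+\mu a_y-Un_ya_y+h_y$. Maximality and the Schwarz inequality give $\operatorname{Re}\omega(a_y^\dagger(\Delta a)_y)\le0$.
\end{proof}

\subsection{Variances and Susceptibilities}

The transverse and longitudinal fields are $P_x=\ii(a_x^\dagger-a_x)$ and $Q_x=a_x^\dagger+a_x$. For a translation covariant family $A_x$ put $A(f)=\sum_xf_x(A_x-\omega(A_x))$. We write $A_k$ for $A(f)$ with $f_x=V^{-1/2}\e^{\ii kx}$. The variance, susceptibility and double commutator of a centred operator $A$ are
\begin{gather*}
S(A)=\tfrac12\omega(A^\dagger A+AA^\dagger),\qquad
\chi(A)=\int_0^\beta\omega(A^\dagger\e^{-tH}A\e^{tH})\,dt,\\
K(A)=\omega([A^\dagger,[H,A]]).
\end{gather*}
Other operators are centred first. These are non-negative quadratic forms. For $A=P,Q,n$ they are diagonal and even in $k$, so their value at $A_k$ equals their value at $A(f)$ for the normalised real function $f\propto\cos kx$.

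Expansion in eigenvectors gives a measure $\pi_A$ on $[0,\infty)$, of mass $S(A)$, with
\begin{equation}\label{spec}
\chi(A)=\int\frac2E\tanh\frac{\beta E}2\,d\pi_A(E),\qquad
K(A)=\int2E\tanh\frac{\beta E}2\,d\pi_A(E).
\end{equation}
From $1\le t\coth t\le1+\min(t,t^2/3)$ and the Schwarz inequality one obtains the standard relations (cf.\ \cite{DLS})
\begin{gather}
\frac{\chi}\beta\le S\le\frac\chi\beta+\min\Big(\frac12\sqrt{\chi K},\ \frac{\beta K}{12}\Big),\label{FB}\\
\chi([H,A])=K(A),\qquad|\omega([A^\dagger,B])|^2\le K(A)\chi(B).\label{Bog}
\end{gather}
Direct computation gives
\begin{equation}\label{Kn}
K(n_k)=2(\tau\varepsilon(k)+hm),\qquad|\omega([n_k^\dagger,P_k])|=2m,
\end{equation}
and, for real $f$,
\begin{equation}\label{KP}
[P(f),[H,P(f)]]=2\langle f,(-\Delta-\mu)f\rangle+U\sum_xf_x^2(4n_x+a_x^2+a_x^{\dagger2}).
\end{equation}
The formula for $Q(f)$ has the opposite sign in front of $a_x^2+a_x^{\dagger2}$. With \eqref{eom2} this yields
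\begin{equation}\label{KPQ}
K(P_k)+K(Q_k)=4(\varepsilon(k)-\mu+2U\rho)\le4(\eh(k)+2U\rho).
\end{equation}
Finally, the momentum distribution $N(k)=\omega(b_k^\dagger b_k)$ satisfies
\begin{equation}\label{Nk}
4N(k)+2=S(P_k)+S(Q_k),\qquad\frac1V\sum_kN(k)=\rho-m^2 .
\end{equation}

\subsection{The Duplicated Gas}

Take a second copy of the gas, denoted by primes, and put $\HH=H+H'$ and $\omega_2=\omega\otimes\omega$. For $\alpha\in[0,\pi/2]$ define Bose operators
\[
\xi_x=\frac{\e^{\ii\alpha}a_x+\e^{-\ii\alpha}a_x'}{\sqrt2},\qquad
\eta_x=\frac{\e^{\ii\alpha}a_x-\e^{-\ii\alpha}a_x'}{\ii\sqrt2}.
\]
The kinetic term and the chemical potential keep their form. The fields acting on $\xi$ and $\eta$ are $h_\xi=\sqrt2h\cos\alpha$ and $h_\eta=\sqrt2h\sin\alpha$, and both are non-negative. At each site
\begin{gather}
a^{\dagger2}a^2+a'^{\dagger2}a'^2=\tfrac12(\xi^2-\eta^2)^\dagger(\xi^2-\eta^2)+2\xi^\dagger\xi\,\eta^\dagger\eta,\label{int}\\
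\xi^\dagger\xi+\eta^\dagger\eta=n+n',\qquad
\xi^\dagger\xi-\eta^\dagger\eta=\e^{-2\ii\alpha}a^\dagger a'+\text{h.c.}\label{rot}
\end{gather}
Hence, in the occupation basis of $\xi$ and $\eta$, the matrix $\HH_{ij}$ is real and $\HH_{ij}\le0$ for $i\ne j$.

\begin{lemma}\label{dia}
Let $g_{ij}=-g_{ji}$ be real and polynomially bounded in the particle number. Define operators by their matrix elements in this basis:
\[
\HH(\theta)_{ij}=\HH_{ij}\e^{\ii\theta g_{ij}},\qquad W_{ij}=\ii\,\HH_{ij}g_{ij},\qquad T_{ij}=-\HH_{ij}g_{ij}^2 .
\]
Then $\Tr\e^{-\beta\HH(\theta)}\le\Tr\e^{-\beta\HH}$ for real $\theta$. The partial expectations $W_1=(\mathrm{id}\otimes\omega)(W)$ and $W_2=(\omega\otimes\mathrm{id})(W)$ satisfy
\begin{equation}\label{key}
\chi(W_1)+\chi(W_2)\le\omega_2(T).
\end{equation}
\end{lemma}
\begin{proof}
Cut off the total particle number and expand the trace in the off-diagonal elements. At $\theta=0$ every term is non-negative, and $\theta$ only multiplies it by a phase. This proves the first claim.

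We have $\HH(\theta)=\HH+\theta W+\theta^2T/2+O(\theta^3)$. Also $\omega_2(W)=0$, because $W$ is antisymmetric. The second derivative of the trace at $\theta=0$ therefore gives $\chi_2(W)\le\omega_2(T)$, where $\chi_2$ is the susceptibility form of $\omega_2$. Now remove the cut-off. Since $\omega$ is stationary, $\chi_2(A\otimes1,W)=\chi(A,W_1)$ for every $A$, and likewise for the second copy. Thus $W_1\otimes1$, $1\otimes W_2$ and the remainder of $W$ are mutually orthogonal for $\chi_2$, and \eqref{key} follows.
\end{proof}

Our main choice of $g$ is built from real affine functions $F_y$ of the operators $n_x+n_x'$. By \eqref{rot} these are diagonal in the basis above. Put $g=F_z-F_y$ when a $\xi$ particle hops from $z$ to $y$. Put $g=-F_y$ when one is created at $y$, and $g=F_y$ when one is annihilated there. In each case $F$ is evaluated on the remaining particles, so $g$ is antisymmetric. For $\eta$ particles take the opposite signs. For the pair conversions in \eqref{int} take $g=0$.

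Then $W=\ii(B_{\xi\xi}-B_{\eta\eta})$, where for $u,v\in\{\xi,\eta,a,a'\}$ and $h_a=h_{a'}=h$,
\[
B_{uv}=\sum_y\Big((-\Delta u-h_u)_y^\dagger F_yv_y-u_y^\dagger F_y(-\Delta v-h_v)_y\Big).
\]
This expression is sesquilinear in $u,v$, because the fields $h_u$ transform in the same way as the operators $u$. Moreover $B_{a'a}=-B_{aa'}^\dagger$. From \eqref{rot} and $-\Delta a-h=Db-sa$ we get
\begin{equation}\label{W}
W=\ii\e^{-2\ii\alpha}B+\text{h.c.},\qquad
B=\sum_y\Big((Db^\dagger)_yF_ya_y'-a_y^\dagger F_y(Db')_y\Big).
\end{equation}
In $T$ the two species enter with the same sign, so
\begin{equation}\label{T}
T=\sum_{u=a,a'}\Big(\sum_{(y,z)}u_y^\dagger(F_y-F_z)^2u_z+h\sum_y(u_y^\dagger F_y^2+F_y^2u_y)\Big).
\end{equation}

\section{Condensation}

The two theorems of this section hold in every dimension and for all values of the parameters.

\begin{theorem}[Infrared Bound]\label{IR}
Let
\[
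r(k)=\frac{\tau\varepsilon(k)+hm}{m^2\varepsilon(k)+hm}\le\frac\rho{m^2}.
\]
Then, for every $k$,
\begin{gather}
\frac2{r(k)\eh(k)}\le\chi(P_k)\le\frac{2r(k)}{\eh(k)},\qquad\chi(Q_k)\le\frac{2r(k)}{\eh(k)},\label{ir}\\
N(k)\le\frac{r(k)}{\beta\eh(k)}+\frac12\Big(r(k)\Big(1+\frac{2U\rho}{\eh(k)}\Big)\Big)^{1/2}.\label{irN}
\end{gather}
\end{theorem}
\begin{proof}
Let $F_y=\varphi_y$ be a real function. The partial expectations of $B$ in \eqref{W} are $m\,b^\dagger(D\varphi)$ and $-m\,b(D\varphi)$. For $\alpha=0$ this gives $W_1=W_2=mP(D\varphi)$. For $\alpha=\pi/4$ it gives $W_1=-W_2=mQ(D\varphi)$. In both cases
\[
\omega_2(T)=4\tau\langle\varphi,-\Delta\varphi\rangle+4hm\|\varphi\|^2 .
\]
With $\varphi\propto\cos kx$, inequality \eqref{key} gives the upper bounds in \eqref{ir}. The lower bound is Bogoliubov's, and follows from \eqref{Bog} and \eqref{Kn}. For \eqref{irN}, insert \eqref{ir} and \eqref{KPQ} in \eqref{FB} and use \eqref{Nk}.
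\end{proof}

Next consider a real vector field $\cA_{yz}=-\cA_{zy}$ on the bonds. Put $\|\cA\|^2=\frac12\sum_{(y,z)}\cA_{yz}^2$ and $j(\cA)=\ii\sum_{(y,z)}\cA_{yz}a_y^\dagger a_z$. Multiplying the hopping terms of $H$ by $\e^{\ii\theta\cA_{yz}}$ raises the free energy by $\theta^2\|\cA\|^2\rho_s(\cA)+o(\theta^2)$, where
\[
\rho_s(\cA)=\tau-\frac{\chi(j(\cA))}{2\|\cA\|^2}.
\]
For constant $\cA$ this is the helicity modulus. For a transverse wave of long wavelength it is the superfluid density of linear response theory \cite{SWZ}. The next result covers both.

\begin{theorem}[Superfluidity]\label{SF}
If $\cA\ne0$ and $\sum_z\cA_{yz}=0$ for all $y$, then
\[
\rho_s(\cA)\ge\frac{m^4}\tau\ge\frac{m^4}\rho .
\]
\end{theorem}
\begin{proof}
Take $\alpha=0$ and a real number $t$. For a hop from $z$ to $y$ put $g=-(1+t)\cA_{yz}$ if the particle is of type $\xi$, and $g=-(1-t)\cA_{yz}$ if it is of type $\eta$. Put $g=0$ otherwise. Then
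\[
W=j(\cA)+j'(\cA)+\ii t\sum_{(y,z)}\cA_{yz}(a_y^\dagger a_z'+a_y'^\dagger a_z).
\]
The partial expectations of the last sum vanish because $\cA$ has no divergence. So $W_1=W_2=j(\cA)$. Since $\omega_2(\xi_y^\dagger\xi_z)=\tau+m^2$ and $\omega_2(\eta_y^\dagger\eta_z)=\tau-m^2$, inequality \eqref{key} reads
\[
2\chi(j(\cA))\le4\|\cA\|^2\big(\tau+2tm^2+t^2\tau\big).
\]
Choose $t=-m^2/\tau$.
\end{proof}

From now on $\nu\ge3$. Separating the term $k=0$ gives, for all $t>0$,
\begin{equation}\label{sum}
\frac1V\sum_{k:\,\eh(k)\le t}\frac1{\eh(k)}\le\frac m{hV}+C_\nu\min(\sqrt t,1).
\end{equation}
In particular $I:=V^{-1}\sum_k\eh(k)^{-1}\le m/(hV)+C_\nu$.

Fix positive numbers $U,\beta_0,\mu_0,m_0$. We call the state $\omega$ \emph{condensed} if
\begin{equation}\label{cond}
m\ge m_0,\qquad\beta\ge\beta_0,\qquad|\mu|\le\mu_0,\qquad v_0/V\le h\le1 .
\end{equation}
The constant $v_0\ge1$ is fixed in the proof of Theorem~\ref{dens}. Like all constants $C$ below, and those implied by $\asymp$, it depends only on $\nu,U,\beta_0,\mu_0,m_0$. By Lemma~\ref{apriori}, \eqref{KPQ} and Theorem~\ref{IR}, a condensed state satisfies
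\begin{equation}\label{basic}
\omega(n_x^2),\ r(k),\ \eh(k),\ I,\ K(P_k),\ K(Q_k)\le C,\qquad s\asymp h,\qquad N(k)\le\frac C{\eh(k)} .
\end{equation}
These bounds use only $hV\ge1$, and not the value of $v_0$.

The \emph{condensed phase} is the set of parameters at which
\[
\rho_0=\lim_{h\downarrow0}\liminf_{L\to\infty}m^2>0 .
\]
At any such point, \eqref{cond} holds with $m_0=\sqrt{\rho_0}/2$ for each $h\in(0,1]$ and all large $L$. Our estimates then survive the limits $L\to\infty$ and $h\downarrow0$, with $\eh(k)$ replaced by $\varepsilon(k)\asymp|k|^2$. This is the meaning of \eqref{main}.

For completeness we check that the condensed phase is present at every coupling and temperature, and that \eqref{cond} can hold for fields vanishing with the volume.

\begin{lemma}\label{exist}
For all $U,\beta_0>0$ there is $\mu_*$ such that $m^2\ge3\rho/4\ge3\mu/(8U)$ whenever $\mu\ge\mu_*$, $\beta\ge\beta_0$ and $hV\ge1$.
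\end{lemma}
\begin{proof}
Equation \eqref{KPQ} at $k=0$ gives $\rho\ge\mu/(2U)$. Suppose that $\bar r:=\max_kr(k)\le2$. Summing \eqref{irN} and using concavity of the square root,
\[
\rho-m^2\le2I/\beta_0+(\tfrac12+U\rho I)^{1/2},\qquad I\le\sqrt\rho+C_\nu .
\]
For $\mu_*$ large the right side is at most $\rho/4$, and then $\bar r\le4/3$. So the continuous function $h\mapsto\bar r$ avoids the interval $(4/3,2]$ for $h\ge1/V$. As $h\to\infty$, Lemma~\ref{apriori} gives $\rho=O(h^{2/3})$, and hence $\bar r\le1+4\nu\rho/(hm)\to1$. Therefore $\bar r\le4/3$ for all $h\ge1/V$.
\end{proof}

\section{Density Fluctuations}

The infrared bound also holds for the ideal gas, whose compressibility is infinite in the condensed phase. The bound on the density must therefore use the repulsion in an essential way. Throughout this section $\omega$ is condensed. We begin with two lemmata.

\subsection{A Density Dependent Gauge Field}

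For $X=\sum_xc_x\tilde n_x$ define $\|X\|_*^2=S(X)+\sum_x|c_x|^2$.

\begin{lemma}\label{weight}
If $c$ is real, then $\omega(a_y^\dagger X^2a_y)\le C\|X\|_*^2$ for all $y$.
\end{lemma}
\begin{proof}
Put $v=\|X\|_*$. Choose $y$ at which $u^2:=\omega(a_y^\dagger X^2a_y)$ is maximal, and take $O=Xa_y$ in \eqref{eeb}. We have
\[
O^\dagger[H,O]=a_y^\dagger X^2[H,a_y]+\tfrac12a_y^\dagger[X,[H,X]]a_y+\tfrac12a_y^\dagger[H,X^2]a_y .
\]
The last term is anti-Hermitian and does not contribute to the real part. In the middle term,
\[
[X,[H,X]]=\sum_{(x,z)}(c_x-c_z)^2a_x^\dagger a_z+h\sum_xc_x^2Q_x ,
\]
so its expectation is at most $Cv^2$ by \eqref{basic}. Maximality gives $\operatorname{Re}\omega(a_y^\dagger X^2(\Delta a)_y)\le0$. The real part of the expectation of the first term is thus at most
\[
\mu u^2+huv-U\omega(a_y^\dagger X^2n_ya_y).
\]
With $Y=X-c_y$ we have $Xa_y=a_yY$. Therefore
\[
u^2=\omega(Y^2n_y),\qquad\omega(a_y^\dagger X^2n_ya_y)=\omega(Y^2n_y^2)-u^2,
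\]
and $\omega(OO^\dagger)=\omega(X^2(n_y+1))\le C(u^2+v^2)$. Inequality \eqref{eeb} now gives $\omega(Y^2n_y^2)\le C(u^2+v^2)$. By the Schwarz inequality,
\[
u^4\le\omega(Y^2)\,\omega(Y^2n_y^2)\le Cv^2(u^2+v^2),
\]
so $u\le Cv$.
\end{proof}

The next lemma bounds the compressibility by an average of the structure factor,
\[
M=\max_k\frac1V\sum_q\frac{S(n_q)+1}{\eh(k-q)} .
\]

\begin{lemma}\label{closed}
For every $k$ we have $\chi(n_k)\le C(1+M)$.
\end{lemma}
\begin{proof}
Let $G$ be the kernel of $D^{-1}$, and let $f\propto\cos kx$ be normalised. Apply Lemma~\ref{dia} with $\alpha=\pi/4$ and
\[
F_y=X_y+X_y',\qquad X_y=\sum_xG(y-x)f_x\tilde n_x .
\]

{\bf The operator $W_1$.} Here $W=B+B^\dagger$. Since $\omega(b)=0$ and $DG=\delta$, formula \eqref{W} gives
\begin{equation}\label{pB}
(\mathrm{id}\otimes\omega)(B)=m\sum_xf_xb_x^\dagger\tilde n_x+\sum_y\Big((Db^\dagger)_y\,\omega(X_yb_y)-a_y^\dagger\,\omega(X_y(Db)_y)\Big).
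\end{equation}
The function $\Gamma(y-x)=\omega(\tilde n_xb_y)$ is real and even. Its Fourier transform $\hat\Gamma(q)=\sum_x\Gamma(x)\e^{\ii qx}$ satisfies $|\hat\Gamma(q)|^2\le S(n_q)N(q)$. The two expectations in \eqref{pB} are convolutions of $f$ with the pointwise products $G\cdot\Gamma$ and $G\cdot D\Gamma$. They therefore equal
\[
\frac{f_y}V\sum_q\frac{\hat\Gamma(q)}{\eh(k-q)}\qquad\text{and}\qquad
\frac{f_y}V\sum_q\frac{\eh(q)\hat\Gamma(q)}{\eh(k-q)} .
\]
For the first sum in \eqref{pB}, use $b^\dagger\tilde n=a^{\dagger2}a-\rho a^\dagger-m\tilde n$ and eliminate $a^{\dagger2}a$ by \eqref{eom}. By \eqref{eom2}, $\Gamma(0)=m(\mu+s)/U-m\rho$. Hence
\[
m\,b_x^\dagger\tilde n_x=\frac mU\big([H,a_x^\dagger]-(Db^\dagger)_x\big)+\Gamma(0)a_x^\dagger-m^2\tilde n_x .
\]
Collect the terms and add the adjoint. Up to a constant,
\begin{equation}\label{identity}
W_1=-2m^2n(f)-\frac{\ii m}U[H,P(f)]+\Big(\kappa(k)-\frac mU\eh(k)\Big)Q(f),
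\end{equation}
where
\[
\kappa(k)=\frac1V\sum_q\hat\Gamma(q)\,\frac{\eh(k)-\eh(q)+\eh(k-q)}{\eh(k-q)} .
\]

{\bf The coefficient $\kappa$.} The function $\sqrt\varepsilon$ is even and subadditive. So the numerator in the last formula has modulus at most $2\eh(k)+2(\eh(k)\eh(k-q))^{1/2}$. By the Schwarz inequality,
\[
\kappa(k)^2\le8\,\eh(k)\,M\,\frac1V\sum_qN(q)\Big(1+\frac{\eh(k)}{\eh(k-q)}\Big).
\]
The last average is at most $CI\le C$, because $N(q)\le C/\eh(q)$ and $\eh(k)\le2\eh(q)+2\eh(k-q)$. Thus $\kappa(k)^2\le C\eh(k)M$. The factor $\eh(k)$ cancels the singularity in \eqref{ir}. The last term of \eqref{identity} therefore has susceptibility at most $C(1+M)$. The commutator term has susceptibility $(m/U)^2K(P_k)\le C$, by \eqref{Bog}.

{\bf The diamagnetic term.} For real $X$ as in Lemma~\ref{weight},
\[
\omega_2(a_y^\dagger(X+X')^2a_y)=\omega(a_y^\dagger X^2a_y)+\rho\,\omega(X^2)\le C\|X\|_*^2 .
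\]
The Schwarz inequality in \eqref{T} then gives
\[
\omega_2(T)\le C\sum_{(y,z)}\|X_y-X_z\|_*^2+Ch\sum_y\|X_y\|_*^2 .
\]
The function $f$ is a combination, with bounded coefficients, of the plane waves $V^{-1/2}\e^{\pm\ii kx}$. For these, $X_y=V^{-1}\sum_p\e^{\ii py}n_{\pm k-p}/\eh(p)$. Consequently
\[
\omega_2(T)\le\frac CV\sum_\pm\sum_p\big(S(n_{\pm k-p})+1\big)\frac{\varepsilon(p)+h}{\eh(p)^2}\le CM .
\]
By \eqref{key}, $\chi(W_1)\le CM$. Solve \eqref{identity} for $n(f)$ and use the triangle inequality for $\sqrt\chi$, together with $m\ge m_0$.
\end{proof}

\subsection{Compressibility and Sound}

\begin{theorem}[Density Fluctuations]\label{dens}
The constant $v_0$ can be chosen so that every condensed state satisfies
\[
\chi(n_k)\asymp1\qquad\text{for all }k .
\]
\end{theorem}
\begin{proof}
By \eqref{Bog} and \eqref{Kn}, $\chi(n_k)\ge4m^2/K(P_k)\ge C^{-1}$. For the upper bound let $\bar\chi=\max_k\chi(n_k)$, which is finite because the volume is finite. We have two bounds on the structure factor:
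\[
S(n_q)\le C(1+\bar\chi),\qquad\frac1V\sum_qS(n_q)=\omega(\tilde n_x^2)\le C .
\]
The first comes from \eqref{FB} and \eqref{Kn}. In the definition of $M$, use the first bound where $\eh(k-q)\le t$ and the second elsewhere. Lemma~\ref{closed} and \eqref{sum} give, for $0<t\le1$,
\[
\bar\chi\le C_1(1+\bar\chi)\Big(\frac1{hV}+\sqrt t\Big)+\frac{C_1}t .
\]
Here $C_1\ge1$ does not depend on $v_0$. Choose $v_0=4C_1$ and $t=(4C_1)^{-2}$. Then $\bar\chi\le\frac12(1+\bar\chi)+C_1/t$, so $\bar\chi\le C$.
\end{proof}

At $k=0$ the theorem says that $\partial\rho/\partial\mu\asymp1$. At positive temperature the variance of the particle number is therefore of order $V$.

\begin{theorem}[Phonons]\label{phon}
In every condensed state, for all $k$,
\begin{equation}\label{var}
S(n_k)\asymp\beta^{-1}+\sqrt{\eh(k)},\qquad
S(P_k)\asymp N(k)+\tfrac12\asymp\frac{\beta^{-1}+\sqrt{\eh(k)}}{\eh(k)} .
\end{equation}
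If $\beta=\infty$ and $A$ is $n_k$ or $P_k$, then
\begin{equation}\label{weightE}
\frac1{S(A)}\int\Big(\frac E{\sqrt{\eh(k)}}+\frac{\sqrt{\eh(k)}}E\Big)\,d\pi_A(E)\le C .
\end{equation}
\end{theorem}
\begin{proof}
We know that $\chi(n_k)\asymp1$ and $K(n_k)\le C\eh(k)$. We also know that $\chi(P_k)\asymp1/\eh(k)$ and $K(P_k)\le C$, and the same upper bounds hold for $Q_k$. Inequality \eqref{FB} and equation \eqref{Nk} give the upper bounds in \eqref{var}.

If $\beta\sqrt{\eh(k)}\le1$, the lower bounds follow from $S\ge\chi/\beta$. Otherwise the upper bounds read $S(n_k)\le C\sqrt{\eh(k)}$ and $S(P_k)\le C/\sqrt{\eh(k)}$. The uncertainty relation $S(n_k)S(P_k)\ge m^2$, used as in \cite{PS}, then gives the lower bounds.

For $\beta=\infty$, \eqref{spec} reads $\int E\,d\pi_A=K(A)/2$ and $\int E^{-1}d\pi_A=\chi(A)/2$. Dividing by $S(A)$ proves \eqref{weightE}.
\end{proof}

In the ground state $\pi_A$ is the spectral measure of $H-E_0$ in the vector $A\Psi$. For $A=n_k$ it is the dynamical structure factor. By \eqref{weightE}, all but a fraction $C/R$ of its weight lies at energies between $R^{-1}\sqrt{\eh(k)}$ and $R\sqrt{\eh(k)}$. When the field is removed this is a linear dispersion law, valid uniformly in the volume down to $k=0$.

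\section{Field Fluctuations}

Theorem~\ref{phon} fixes the scale of the transverse field fluctuations. We now identify their distribution. The following lemma combines Gaussian domination with a region free of zeros. The absence of zeros is obtained from the duplicated system, an idea due to Dunlop for plane rotators \cite{Du}.

\begin{lemma}\label{LY}
Let $\omega$ be condensed and $f$ real. For $\lambda\in\mathbb C$ with $|\lambda|\,\|f\|_\infty\le h/2$ put $H_\lambda=H-\lambda P(f)$. If $\beta<\infty$, then
\[
0<\frac{|\Tr\e^{-\beta H_\lambda}|}{\Tr\e^{-\beta H}}\le\exp\big(C\beta|\lambda|^2\langle f,D^{-1}f\rangle\big).
\]
If $\beta=\infty$ and $w>0$, then
\[
0<|\langle\Psi,\e^{-w(H_\lambda-E_0)}\Psi\rangle|\le\exp\big(Cw|\lambda|^2\langle f,D^{-1}f\rangle\big).
\]
\end{lemma}
\begin{proof}
{\bf Absence of zeros.} The source term of $H_\lambda$ is $-\sum_x(u_xa_x^\dagger+v_xa_x)$, with $u=h+\ii\lambda f$ and $v=h-\ii\lambda f$. Give the second copy the sources $\bar u,\bar v$. Its trace, or its ground state matrix element, is then the complex conjugate of that of the first copy. For $\alpha=\pi/4$,
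\begin{align*}
va+\bar va'&=(\operatorname{Re}v+\operatorname{Im}v)\,\xi+(\operatorname{Re}v-\operatorname{Im}v)\,\eta,\\
ua^\dagger+\bar ua'^\dagger&=(\operatorname{Re}u-\operatorname{Im}u)\,\xi^\dagger+(\operatorname{Re}u+\operatorname{Im}u)\,\eta^\dagger .
\end{align*}
All four coefficients are non-negative. So the duplicated semigroup has non-negative entries and a positive diagonal. By the Perron--Frobenius theorem, the unique ground state $\Psi\otimes\Psi$ of $\HH$ has non-negative components in the same basis, up to a phase. Both squared moduli are therefore positive.

{\bf Upper bounds.} By the Trotter formula and H\"older's inequality it suffices to treat real $\lambda$. Let $\Phi(\lambda)$ be the free energy of $H_\lambda$, or its ground state energy if $\beta=\infty$. We must show that
\[
\Phi(0)-\Phi(\lambda)\le C\lambda^2\langle f,D^{-1}f\rangle .
\]
Let $\omega_\lambda$ be the Gibbs state of $H_\lambda$. Lemma~\ref{apriori} gives $\omega_\lambda(n_x)\le C$ at every site. Put $\mathsf p=\omega_\lambda(P(f))$. The free energy functional of $H$, evaluated at $\omega_\lambda$, exceeds its minimum by
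\[
\mathsf x=\Phi(\lambda)+\lambda\mathsf p-\Phi(0)\ge0 .
\]
Use $\omega_\lambda\otimes\omega$ as a trial state for $\HH(\theta)$, with $\alpha=0$ and $F=\varphi=D^{-1}f$. The expectation of $W$ is $m\mathsf p$. Since $|\e^{\ii t}-1-\ii t|\le t^2/2$, the expectation of $\HH(\theta)-\HH-\theta W$ is at most $C\theta^2\langle\varphi,D\varphi\rangle$. The first part of Lemma~\ref{dia} and the variational principle give
\[
0\le\mathsf x+\theta m\mathsf p+C\theta^2\langle f,D^{-1}f\rangle\qquad\text{for all real }\theta .
\]
Hence $\mathsf p^2\le C\mathsf x\langle f,D^{-1}f\rangle$, and
\[
\Phi(0)-\Phi(\lambda)=\lambda\mathsf p-\mathsf x\le C\lambda^2\langle f,D^{-1}f\rangle .\qedhere
\]
\end{proof}

\begin{theorem}[Field Fluctuations]\label{clt}
Fix $\beta$. Consider a sequence of condensed states and real functions $f$ with $\|f\|_2=1$ and $\sigma^2:=S(P(f))\to\infty$. Assume that
\begin{itemize}
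\item $\|f\|_\infty=o(h\sigma)$, if $\beta<\infty$;
\item $\|f\|_\infty=o(h\sigma^3)$ and $\langle f,D^{-1}f\rangle=O(\sigma^4)$, if $\beta=\infty$.
\end{itemize}
Then $\omega(\e^{\ii tP(f)/\sigma})\to\e^{-t^2/2}$ for every real $t$.
\end{theorem}
\begin{proof}
Put $A=P(f)/\sigma$. We use an elementary fact. Suppose that $Z$ is analytic and free of zeros in $|\lambda|\le R$, with $Z(0)=1$, $Z'(0)=0$ and $\log|Z(\lambda)|\le C|\lambda|^2$. By the Borel--Carath\'eodory inequality, the $j$th Taylor coefficient of $\log Z$ has modulus at most $2CR^{2-j}$. Along a sequence with $R\to\infty$ we therefore have
\begin{equation}\label{quad}
\log Z(\lambda)=\tfrac12Z''(0)\lambda^2+o(1),\qquad\text{locally uniformly in }\lambda .
\end{equation}

{\bf Positive temperature.} Let $Z(\lambda)=\Tr\e^{-\beta H+\lambda A}/\Tr\e^{-\beta H}$. For real $\lambda$ let $\omega_\lambda$ now denote the corresponding Gibbs state. By \eqref{FB} and \eqref{ir}, $\sigma^2\ge\langle f,D^{-1}f\rangle/(C\beta)$. So Lemma~\ref{LY} gives \eqref{quad}, with $R=\beta h\sigma/(2\|f\|_\infty)$.

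Let $\mathsf d_\lambda$ be the non-negative form $S-\chi/\beta$ in the state $\omega_\lambda$. By \eqref{FB}, \eqref{KP} and Lemma~\ref{apriori},
\[
\mathsf d_\lambda(A,A)=O(\sigma^{-2})
\]
for bounded real $\lambda$. In particular $Z''(0)=1-\mathsf d_0(A,A)\to1$, and $Z(\lambda)\to\e^{\lambda^2/2}$.

It remains to pass from $Z$ to the law of $A$. Fix a real $\lambda_0$ and a real continuous function $g$ of compact support. The operator $G_\lambda=\e^{(\lambda_0-\lambda)A}g(A)$ is bounded, and $\mathsf d_\lambda(G_\lambda,G_\lambda)\le\|G_\lambda\|^2$. Duhamel's formula and the Schwarz inequality give
\[
\frac d{d\lambda}\big(Z(\lambda)\,\omega_\lambda(G_\lambda)\big)=-Z(\lambda)\,\mathsf d_\lambda(A,G_\lambda)=O(\sigma^{-1}).
\]
Integrating from $0$ to $\lambda_0$,
\[
\omega(\e^{\lambda_0A}g(A))=Z(\lambda_0)\,\omega_{\lambda_0}(g(A))+o(1).
\]
The laws of $A$ under $\omega$ and $\omega_{\lambda_0}$ are tight, since $\omega_\lambda(A^2)=Z''(\lambda)/Z(\lambda)+\mathsf d_\lambda(A,A)$ is bounded. Let $g\uparrow1$. Every limiting law of $A$ under $\omega$ then has Laplace transform $\e^{\lambda_0^2/2}$, so it is the standard Gaussian.

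{\bf Ground state.} Put $\tilde H=H-E_0$. Fix $\delta>0$, and let
\[
w=\delta\sigma^2,\qquad Z(\lambda)=\langle\Psi,\e^{-w\tilde H+\lambda A}\Psi\rangle .
\]
Lemma~\ref{LY} and the hypotheses give \eqref{quad}, with $R=\delta h\sigma^3/(2\|f\|_\infty)$. Since $wK(A)\le C\delta$,
\[
Z''(0)=2\int_0^1(1-u)\langle A\Psi,\e^{-uw\tilde H}A\Psi\rangle\,du\in[1-C\delta,1].
\]
For $0\le u\le1$ compare $\psi_u=\e^{u(-w\tilde H+\ii tA)}\Psi$ with $\phi_u=\e^{\ii utA}\Psi$. As $\tilde H\ge0$,
\[
\frac d{du}\|\psi_u-\phi_u\|^2=-2w\operatorname{Re}\langle\psi_u-\phi_u,\tilde H\psi_u\rangle\le\frac w2\langle\phi_u,\tilde H\phi_u\rangle .
\]
The unitary $\e^{\ii utA}$ shifts $a_x$ by $-utf_x/\sigma$. Hence $\langle\phi_u,\tilde H\phi_u\rangle$ is a quartic polynomial in $ut/\sigma$. Its constant and linear terms vanish, and its other coefficients are bounded by \eqref{basic} and $\|f\|_2=1$. For large $\sigma$ it is thus at most $Ct^2/\sigma^2$. It follows that
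\[
|Z(\ii t)-\omega(\e^{\ii tA})|^2\le C\delta t^2 .
\]
Take the limit along the sequence, and then let $\delta\downarrow0$.
\end{proof}

The theorem applies at every point of the condensed phase. Let $f$ be a fixed smooth profile of compact support, dilated to length $\ell$ and normalised. Take $L\to\infty$ first, and then $\ell\to\infty$ and $h\downarrow0$ together. By \eqref{var}, $\sigma^2\asymp(\ell^{-2}+h)^{-1}$ for $\beta<\infty$, and $\sigma^2\asymp(\ell^{-2}+h)^{-1/2}$ for $\beta=\infty$. The hypotheses then reduce to $h\gg\ell^{-(\nu+2)/2}$ and $h\gg\ell^{-(\nu+3)/2}$ respectively. Both ranges contain fields $h\ll\ell^{-2}$, which are too weak to affect the order of the variance.

\section{Concluding Remarks}

Our results can be compared directly with those of \cite{LV}. The field used there corresponds to $h=L^{-\alpha_*}$, with $\alpha_*=\nu/2-\gamma$ and $-\nu/2<\gamma<\nu/2$. Suppose that $m$ stays bounded away from zero along this limit. By Lemma~\ref{exist} this holds at every $U$ and $\beta$ when $\mu$ is large. For a mode $k=2\pi j/L$ with $j$ fixed, put $\alpha_j=\alpha_*$ if $j=0$ and $\alpha_j=\min(\alpha_*,2)$ otherwise. By Theorem~\ref{phon} the standard deviations are of order $L^\delta$, with the following exponents $\delta$.
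\begin{center}
\begin{tabular}{l|c|c}
 & field $P_k$ & density $n_k$\\ \hline
interacting gas, $\beta<\infty$ & $\alpha_j/2$ & $0$\\
interacting gas, $\beta=\infty$ & $\alpha_j/4$ & $-\alpha_j/4$\\
free gas of \cite{LV}, $\beta<\infty$, lowest modes & $\alpha_*/2$ & $\alpha_*/2$
\end{tabular}
\end{center}
Thus any on-site repulsion removes the density anomaly of the condensed phase, while the field anomaly remains. By Theorem~\ref{clt} the field fluctuations are Gaussian for all $\gamma$ when $j=0$. For $j\ne0$ they are Gaussian for $\gamma>-1$ at positive temperature, and for $\gamma>-3/2$ in the ground state. For $\nu=3$ the last range is the whole interval.

Several questions are left open. We have determined orders of magnitude, and not the limiting constants. In particular we do not prove Josephson's relation \cite{J}, or that the spectral weight in \eqref{weightE} shrinks to a single line. Nor does \eqref{weightE} exclude lower excitations of small weight, so it is not Landau's criterion. We have not identified the limiting distribution of the density, or that of the field when $h$ vanishes faster than Theorem~\ref{clt} allows.

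Finally, the sign structure in \eqref{int} relies on the interaction being on-site. An interaction between different sites produces an exchange term of the wrong sign, so the continuum gas needs a further idea. On the other hand, Lemma~\ref{dia} does not use translation invariance. It remains valid with attractive walls, traps or random potentials, and may be useful there.

\end{document}
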